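\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\J}{\mathbf J}
\newcommand{\x}{\mathbf x}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}

\title{Mean-field interacting particle system: the limit of the top Lyapunov exponents via propagation of chaos for derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

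\begin{document}
\maketitle

\begin{abstract}
We study the Lyapunov exponents $\lambda_1^N\ge\lambda_2^N\ge\cdots$ of $N$ diffusions on the $d$-dimensional torus in smooth mean-field interaction. Takeuchi, Chat\'e, Ginelli, Politi and Torcini predicted that, in a globally coupled system, a band of $o(N)$ exponents converges to a common value strictly above the exponent of one particle forced by the mean field. We prove this for diffusions and identify the value. Under linear stability of the mean-field equilibrium and two non-degeneracy conditions, $\lambda_k^N$ converges, for every fixed $k$, to the growth rate of the \emph{first moment} of the Jacobian of the limiting particle. The limit is zero for $d=1$ and positive for $d\ge2$. No smallness or sign condition is imposed on the interaction. The main tool is the $1/N$ bound on the off-diagonal derivatives of the particle system.
\end{abstract}

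\tableofcontents

\section{Introduction}
Large populations of identical units coupled through their average are used to model oscillators, neurons and plasmas. Propagation of chaos says that, on a bounded time interval, each unit behaves like an independent particle driven by a deterministic mean field. Sensitivity to initial conditions is measured by Lyapunov exponents, which require an infinite time interval. It is natural to ask whether the limiting particle determines these as well.

We consider this question for the system
\begin{equation}\label{eq:model}
dX^{i,N}_t=\frac1N\sum_{j=1}^NK(X^{i,N}_t,X^{j,N}_t)\,dt+\sigma\,dW^i_t,\qquad i=1,\dots,N,
\end{equation}
on $\T=(\R/2\pi\mathbb Z)^d$. Here $K\in C^\infty(\T\times\T;\R^d)$, $\sigma>0$, and the $W^i$ are independent Brownian motions. The stochastic flow of \eqref{eq:model} has Lyapunov exponents $\lambda^N_1\ge\dots\ge\lambda^N_{Nd}$. At equilibrium the limiting particle is a diffusion on $\T$, with Jacobian $J_t$ and top exponent $\bar\lambda=\lim t^{-1}\log|J_t|$.

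Exchanging the limits $t\to\infty$ and $N\to\infty$ would give $\lambda_1^N\to\bar\lambda$. Takeuchi, Chat\'e, Ginelli, Politi and Torcini \cite{TCGPT} argued that this is wrong for globally coupled systems. From simulations and a diffusion approximation, they predicted that the bulk of the spectrum takes the one-particle value, while a sub-extensive band at the top converges to a strictly larger value. Their estimate for it is $\bar\lambda+D/2$, where $D$ is the diffusion constant of $\log|J_t|$. The effect is called coupling pressure in \cite{GTCPT}, and is related to Daido's coupling sensitivity for two units \cite{Da}. Velasco, L\'opez and Paz\'o \cite{VLP} later contested the predicted speed of convergence for maps with positive multipliers.

The rigorous results that we know address other regimes. Comets, Moreno Flores and Ram\'irez \cite{CMR} obtain large-$N$ asymptotics for products of $N\times N$ matrices with independent positive entries, where no cancellation can occur. Blumenthal, Xue and Yang \cite{BXY} estimate all exponents of noisy coupled standard maps at fixed $N$ and large nonlinearity, and raise the question of the limit $N\to\infty$. Ahmad and Tanzi \cite{AT} relate the exponents of mean-field observables of coupled maps to the linearized self-consistent transfer operator. Gess, Gvalani and Hu \cite{GGH} study synchronization for the limiting McKean--Vlasov equation. To our knowledge, the limit of $\lambda_1^N$ for \eqref{eq:model} has not been identified before.

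Our main result is that, under the assumptions of Section \ref{s:ass} and for a unique equilibrium,
\begin{equation}\label{eq:intro}
\lim_{N\to\infty}\lambda^N_k=\Lambda:=\lim_{t\to\infty}\frac1t\log\E|J_t|\;>\;\bar\lambda\qquad\text{for every fixed }k.
\end{equation}
Only $o(N)$ exponents exceed $\bar\lambda$ by a fixed margin. If $\log|J_t|$ were a Brownian motion with drift, $\Lambda$ would equal $\bar\lambda+D/2$, so the value in \cite{TCGPT} is the Gaussian approximation of the true limit. We also prove that $\Lambda>0$ when $d\ge2$. The number of positive exponents then tends to infinity, whatever the sign of $\bar\lambda$.

The starting point is an idea of Amorino, Nourdin and Shevchenko \cite{ANS}, who studied drift estimation under fractional noise. They showed that the Malliavin derivative $D^j_sX^{i,N}_t$ is close to that of an independent particle for $i=j$, and is almost surely $O(1/N)$ for $i\ne j$. They used the second bound to control the effect of the interaction on a sum over all particles. See \cite{Zh} for later finite-time results on derivatives. For additive noise, the Malliavin derivative is $\sigma$ times the Jacobian of the flow from time $s$ to time $t$. Each of its block columns thus has one block of order one and $N-1$ blocks of order $1/N$. The two parts balance in the $\ell^1$ norm, which is why the first moment appears in \eqref{eq:intro}.

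The difficult half of \eqref{eq:intro} is the lower bound. A tangent vector may concentrate on a few particles, so that no law of large numbers applies, and the interaction may cancel its growth. We show that a concentrated vector feeds a component spread over all particles. We also show that part of this component cannot be cancelled, because the field acting on a typical particle hardly depends on that particle's own noise.

Section \ref{s:ass} contains the assumptions and the propagation of chaos estimates. The main results are stated in Section \ref{s:main} and applied to gradient systems in Section \ref{s:ex}. Section \ref{s:concl} lists what remains open. Section \ref{s:prel} collects preliminary results. The proofs are in Sections \ref{s:proofs} and \ref{s:aux}.

\subsection*{Notation}
We write $|\cdot|$ for the Euclidean norm and the associated operator norm, and $dy$ for normalized Lebesgue measure on $\T$. For $u\in(\R^d)^N$ we put $\|u\|=\sum_i|u^i|$. The empirical measure of $\x=(x^1,\dots,x^N)\in\T^N$ is $\mu_\x$, and $\mathcal W_1$ is the Wasserstein distance. The singular values of a matrix are $s_1\ge s_2\ge\cdots$. With $\partial_1K,\partial_2K$ the Jacobian matrices of $K$ in its two arguments, we set
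\[
b_\nu(y)=\int K(y,z)\,\nu(dz),\qquad B=\partial_2K,\qquad L=\sup|\partial_1K|+\sup|\partial_2K|.
\]
Positive constants $c,C$ may depend on $K,\sigma,d$, the equilibrium $\mu$ and the index $k$. Constants $C_T$ may also depend on $T$. None depends on $N$.

\section{Exponents and assumptions}\label{s:ass}
The process $\mathbf X_t=(X^{i,N}_t)_{i\le N}$ is elliptic on a compact manifold, so it has a unique invariant law $\pi_N$. Let $\J_t$ be its Jacobian with respect to the initial condition, and let $\mu^N_t=\mu_{\mathbf X_t}$. Then $u_t=\J_tu$ solves
\begin{equation}\label{eq:tangent}
\dot u^i_t=\nabla b_{\mu^N_t}(X^{i,N}_t)u^i_t+\frac1N\sum_jB(X^{i,N}_t,X^{j,N}_t)u^j_t .
\end{equation}
The matrix of this linear equation has norm at most $L$, both for $\|\cdot\|$ and for the Euclidean norm. The Lyapunov exponents are the deterministic limits $\lambda^N_k=\lim_{t\to\infty}t^{-1}\log s_k(\J_t)$, with $\mathbf X_0\sim\pi_N$.

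A probability measure $\mu$ on $\T$ is an \emph{equilibrium} if it is invariant for
\begin{equation}\label{eq:frozen}
dX_t=b_\mu(X_t)\,dt+\sigma\,dW_t .
\end{equation}
It then has a smooth positive density, also denoted by $\mu$. Put $A=\nabla b_\mu$, and note that $\int A(y)\,dy=0$. Let $J_{s,t}$ solve $\partial_tJ_{s,t}=A(X_t)J_{s,t}$ with $J_{s,s}=I$, and write $J_t=J_{0,t}$. Define
\[
m(t)=\inf_{x,\,|v|=1}\E_x|J_tv|,\qquad M(t)=\sup_{x,\,|v|=1}\E_x|J_tv|,
\]
\[
\bar\lambda(\mu)=\lim_{t\to\infty}\frac1t\log|J_t|,\qquad\Lambda(\mu)=\lim_{t\to\infty}\frac1t\log M(t).
\]
Thus $\Lambda$ is the moment Lyapunov exponent of order one \cite{Ar84}. By the Markov property, $M$ is submultiplicative and $m$ is supermultiplicative. Hence the last limit exists and
\begin{equation}\label{eq:mM}
m(t)\le e^{\Lambda t}\le M(t).
\end{equation}

\begin{assumption}[Equilibria]\label{a:eq}
There is a compact set $\cM$ of equilibria such that $\pi_N(\mu_\x\in O)\to1$ for every weakly open set $O\supset\cM$.
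\end{assumption}

This holds, for instance, when every solution of the McKean--Vlasov equation converges to $\cM$, because any limit law of $\mu_\x$ is invariant under that equation.

\begin{assumption}[Irreducibility]\label{a:irr}
For each $\mu\in\cM$, the matrices $A(y)$, $y\in\T$, are not all zero and have no common invariant subspace other than $\{0\}$ and $\R^d$.
\end{assumption}

Since $A$ has mean zero, Assumption \ref{a:irr} has the following consequence:
\begin{equation}\label{eq:kernel}
\text{if }y\mapsto A(y)v\text{ is constant, then }v=0.
\end{equation}
Let $\mathsf E=\{e\in\R^d:(\partial_1K+\partial_2K)e\equiv0\}$ be the space of translation symmetries of $K$.

\begin{assumption}[Coupling]\label{a:coup}
$B$ is not identically zero. If $\mu\in\cM$, $e\in\R^d$, and $y\mapsto A(y)e+\int B(y,z)e\,\mu(dz)$ is constant, then $e\in\mathsf E$.
\end{assumption}

For $K(y,z)=F(y)+G(y-z)$ this function is $\nabla F(y)e$, which has mean zero. Assumption \ref{a:coup} then says only that $G$ is not constant. By \eqref{eq:kernel}, the same is true for $K(y,z)=F(y)+G(z)$.

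\begin{assumption}[Linear stability]\label{a:stab}
For each $\mu\in\cM$, the linearized McKean--Vlasov operator
$\cL\eta=\frac{\sigma^2}2\Delta\eta-\dv(\eta b_\mu+\mu b_\eta)$
has no eigenvalue with positive real part.
\end{assumption}

Neutral eigenvalues are allowed, and this assumption is used only for the upper bound.

\subsection{Propagation of chaos}
Fix an equilibrium $\mu$ and an initial configuration $\x$. Let $\bar X^i$ solve \eqref{eq:frozen} from $x^i$ with noise $W^i$, and let $J^i_{s,t}$ be its Jacobian. We make the positions independent but keep the interaction between tangent vectors: $U_t=\bar\J_tu$ is defined by $U_0=u$ and
\begin{equation}\label{eq:U}
\dot U^i_t=A(\bar X^i_t)U^i_t+\frac1N\varphi_t(\bar X^i_t),\qquad\varphi_t(y)=\sum_jB(y,\bar X^j_t)U^j_t .
\end{equation}
The next proposition is the form of the estimates of \cite{ANS} that we need.

\begin{proposition}\label{p:poc}
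Let $T>0$.
\begin{enumerate}
\item Along any sequence with $N\to\infty$ and $\mu_\x\to\mu$, we have $\E\sup_{t\le T}\|\J_t-\bar\J_t\|_{\rm op}\to0$, for the operator norm induced by either $\|\cdot\|$ or $|\cdot|$.
\item Let $t\le T$ and $w_i=|u^i|+\|u\|/N$. Then $|U^i_t-J^i_tu^i|\le C_T\|u\|/N$. If the path $\bar X^i$ is replaced in \eqref{eq:U} by any other continuous path, the new solution $(\tilde U,\tilde\varphi)$ satisfies
\[
\|U_t-\tilde U_t\|+\|\varphi_t-\tilde\varphi_t\|_\infty\le C_Tw_i .
\]
\end{enumerate}
\end{proposition}

\section{Main results}\label{s:main}
\subsection{Asymptotics of the top exponents}

\begin{theorem}\label{t:main}
Under Assumptions \ref{a:eq}, \ref{a:irr} and \ref{a:coup}, for every $k\ge1$,
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\lambda^N_k\ge\inf_\cM\Lambda .
\end{equation}
Under Assumptions \ref{a:eq} and \ref{a:stab},
\begin{equation}\label{eq:upper}
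\limsup_{N\to\infty}\lambda^N_1\le\sup_\cM\Lambda .
\end{equation}
In particular, if all four assumptions hold and $\Lambda$ is constant on $\cM$, then $\lambda^N_k\to\Lambda$ for every $k$.
\end{theorem}

The function $\Lambda$ is constant on $\cM$ when $\cM$ consists of one equilibrium, or of translates of one equilibrium. The next theorem locates the limit.

\begin{theorem}\label{t:sign}
Under Assumption \ref{a:irr}, $\Lambda$ is continuous on $\cM$ and $\Lambda>\bar\lambda$ on $\cM$. Moreover $\Lambda=0$ if $d=1$, and $\Lambda>0$ if $d\ge2$.
\end{theorem}

Thus, for $d\ge2$, Assumptions \ref{a:eq}--\ref{a:coup} imply that the number of positive Lyapunov exponents tends to infinity with $N$.

\subsubsection{The route to the lower bound}
The bound \eqref{eq:lower} rests on three propositions, in which $\mu\in\cM$ is fixed and Assumptions \ref{a:irr} and \ref{a:coup} hold.

By \eqref{eq:tangent}, $\J_t$ fixes the vectors $(e,\dots,e)$ with $e\in\mathsf E$. It therefore acts on the quotient of $(\R^d)^N$ by these vectors, which we equip with the norm
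\[
\|u\|_*=\min_{e\in\mathsf E}\sum_i|u^i-e|.
\]
We have $e^{-Lt}\|u\|_*\le\|\J_tu\|_*\le e^{Lt}\|u\|_*$.

For $v\in\R^d$ and a continuous field $\psi_t(y)\in\R^d$, let $V_t=V_t(X;v,\psi)$ solve
\begin{equation}\label{eq:V}
\dot V_t=A(X_t)V_t+\psi_t(X_t),\qquad V_0=v.
\end{equation}
With this notation, \eqref{eq:U} reads $NU^i_t=V_t(\bar X^i;Nu^i,\varphi)$. For deterministic $\psi$, define
\[
q(x,v,\psi)=\inf_f\E_x|V_1-f(X_1)|,
\]
where $f$ ranges over measurable maps $\T\to\R^d$. This measures the part of the tangent vector that the position does not determine. That part grows at rate $\Lambda$ whatever the field does later (Lemma \ref{l:q}).

Given $\cH\subset\{1,\dots,N\}$, let $\cG=\sigma(W^j:j\in\cH)$. With $\varphi$ the field generated by $u$ in \eqref{eq:U}, set
\[
S(u)=\frac1N\sum_{i\notin\cH}q\big(x^i,Nu^i,\E[\varphi\,|\,\cG]\big).
\]
This random variable depends only on the noise up to time $1$.

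\begin{proposition}\label{p:growth}
There is $c_0>0$ such that, for all $T\ge1$, $N$, $\x$, $\cH$ and $\|u\|\le k$,
\[
\E\big(c_0e^{\Lambda T}S(u)-\|\bar\J_Tu\|_*\big)_+\le C_T\Big(\max_{i\notin\cH}|u^i|+\frac1N\Big)^{1/2}.
\]
\end{proposition}

So $\cH$ must contain the large coordinates of $u$. The second proposition shows that $S$ stays away from zero, even if these coordinates carry all of $u$. For vectors $u_1,\dots,u_k$ and $\alpha\in\R^k$, write $u_\alpha=\sum_l\alpha_lu_l$.

\begin{proposition}\label{p:seed}
Consider a sequence with $N\to\infty$ and $\mu_\x\to\mu$, and vectors $u_1,\dots,u_k\in(\R^d)^N$ such that
\begin{equation}\label{eq:basis}
\|u_l\|=1\ \text{ for all }l,\qquad\|u_\alpha\|_*\ge|\alpha|_\infty\ \text{ for all }\alpha .
\end{equation}
After relabelling the particles and passing to a subsequence, there are sets $\cH=\cH_N$ and numbers $s,p>0$ such that
\[
\max_l\max_{i\notin\cH}|u^i_l|\to0,\qquad\P\Big(\min_{|\alpha|_\infty=1}S(u_\alpha)\ge s\Big)\ge p .
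\]
\end{proposition}

The numbers $s,p$ depend on the sequence. We recover uniformity by letting the time horizon depend on the state. For a $k$-dimensional subspace $\cU$ of the quotient, put
\[
Y_t(\cU)=\log\min\{\|\J_tu\|_*:u\in\cU,\ \|u\|_*=1\}.
\]

\begin{proposition}\label{p:stop}
Let $a<\Lambda(\mu)$. There is an integer $n$ with the following property. If $N\ge n$, $\mathcal W_1(\mu_\x,\mu)<1/n$ and $\dim\cU=k$, then some stopping time $\tau$ with values in $\{1,\dots,n\}$ satisfies $\E_\x[Y_\tau(\cU)-a\tau]\ge0$.
\end{proposition}

\subsection{The bulk of the spectrum}
The exponents in Theorem \ref{t:main} belong to a sub-extensive band.

\begin{theorem}\label{t:bulk}
Let Assumption \ref{a:eq} hold and put $\lambda_*=\sup_\cM\bar\lambda$. Then
\[
\frac1N\sum_{k=1}^{Nd}(\lambda^N_k-\lambda_*)_+\to0 .
\]
If $d=1$ and $\bar\lambda$ is constant on $\cM$, then $\frac1N\sum_k|\lambda^N_k-\bar\lambda|\to0$.
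\end{theorem}

\section{Examples}\label{s:ex}
Let $K(y,z)=-\nabla\Phi(y)-\nabla\Psi(y-z)$, where $\Phi,\Psi$ are smooth and $\Psi$ is even and not constant. Let $\cM$ be the set of minimizers of the free energy
\[
\mathcal F(\nu)=\frac{\sigma^2}2\int\nu\log\nu\,dy+\int\Phi\,d\nu+\frac12\int\Psi*\nu\,d\nu .
\]
Say that a function on $\R^d$ \emph{splits} if it is constant, or has the form $f(Py)+g(y-Py)$ for an orthogonal projection $P\ne0,I$.

\begin{corollary}\label{c:grad}
Assumptions \ref{a:eq}, \ref{a:coup} and \ref{a:stab} hold for every $\sigma>0$. If $\Phi+\Psi*\mu$ does not split for any $\mu\in\cM$, then Assumption \ref{a:irr} holds too, and Theorems \ref{t:main}, \ref{t:sign} and \ref{t:bulk} apply.
\end{corollary}

For the noisy Kuramoto model, $d=1$, $\Phi=0$ and $\Psi(y)=-\kappa\cos y$. When $\kappa>\sigma^2$ the uniform law is not a minimizer, so the corollary applies. Hence $\lambda^N_k\to0$ for every $k$, although the limiting particle has a negative exponent.

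For $d=2$, let $\Phi_*(y)=\cos y_1+\cos y_2+\cos(y_1+y_2)$ and $\mu\propto e^{-2\Phi_*/\sigma^2}$. Take $\Psi(y)=\kappa\cos y_1$ with $\kappa>0$, and $\Phi=\Phi_*-\Psi*\mu$. Then $\mathcal F$ is strictly convex and $\mu$ is a critical point, so $\cM=\{\mu\}$. The Hessians of $\Phi_*$ span the symmetric matrices, so $\Phi_*$ does not split. Hence $\lambda^N_k\to\Lambda>\max(0,\bar\lambda)$, and the limit does not depend on $\kappa>0$. At $\kappa=0$ the particles are independent and $\lambda^N_1=\bar\lambda$. The limiting exponent therefore jumps when the coupling is switched on.

\section{Conclusion and future perspectives}\label{s:concl}
We have proved, for mean-field diffusions, the existence of the upper band predicted in \cite{TCGPT}, and we have identified its position. The proof uses compactness and gives no rate. It therefore does not decide between the finite-size corrections proposed in \cite{TCGPT} and \cite{VLP}, nor whether the band contains about $\log N$ exponents.

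We have not treated the lower edge of the spectrum, or the full limit of the bulk for $d\ge2$. Periodic or chaotic mean fields would require a time-dependent version of Lemma \ref{l:moment}. The noiseless models simulated in \cite{TCGPT} are not covered, since our proof uses ellipticity.

\section{Preliminaries}\label{s:prel}
\subsection{Classical tools}
The ergodic theorems of Kingman and Oseledets \cite[Chapter 3]{Ar98} give the following for $\mathbf X_0\sim\pi_N$, and likewise for $J_t$ with $X_0\sim\mu$. The limits defining the exponents hold almost surely and, by boundedness, in $L^1$. For every $T>0$,
\begin{equation}\label{eq:kingman}
\sum_{l\le k}\lambda^N_l\le\frac1T\,\E\sum_{l\le k}\log s_l(\J_T).
\end{equation}
For Lebesgue-almost every deterministic $u$,
\begin{equation}\label{eq:generic}
\lambda^N_1=\lim_{t\to\infty}\frac1t\,\E\log\|\J_tu\| .
\end{equation}
We also use four standard facts.
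\begin{itemize}
\item (Efron--Stein \cite{BLM}.) If a function of independent variables changes by at most $\delta_i$ when the $i$-th variable is changed, its variance is at most $\sum_i\delta_i^2$.
\item (Auerbach.) A $k$-dimensional normed space has a basis of unit vectors $u_l$ such that $\sum_l\alpha_lu_l$ has norm at least $|\alpha|_\infty$ for all $\alpha$.
\item (Mirsky \cite{Bh}.) Square matrices satisfy $\sum_l(s_l(P)-s_l(Q))^2\le\|P-Q\|_{\rm HS}^2$.
\item (\cite[Section IV.3]{EN}.) The growth bound of an analytic semigroup equals the spectral bound of its generator.
\end{itemize}

\subsection{Technical results}
The next three lemmas concern the single diffusion \eqref{eq:frozen}, under Assumption \ref{a:irr}. Let $\cA$ be the linear span of $A(\T)$, and let $\mathbb G$ be the group generated by the matrices $e^R$, $R\in\cA$. Let $\Sigma_t$ be the closure of the set of products $e^{t_nA(y_n)}\cdots e^{t_1A(y_1)}$ with $t_i\ge0$ and $\sum_it_i=t$.

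\begin{lemma}\label{l:support}
Let $t>0$.
\begin{enumerate}
\item For every $x$, the law of $(X_t,J_t)$ under $\P_x$ has support $\T\times\Sigma_t$.
\item The sets $\Sigma_t$ contain $I$ and increase with $t$. Their union contains $\mathbb G$.
\item For every $v\ne0$, the set $\Sigma_tv$ spans $\R^d$.
\item If $d\ge2$ and $v\ne0$, the closed convex cone generated by $\mathbb Gv$ is $\R^d$.
\end{enumerate}
\end{lemma}

The second lemma is an analogue of the quasi-multiplicativity of irreducible matrix products \cite{Fe}.

\begin{lemma}\label{l:moment}
For all $t\ge0$, $ce^{\Lambda t}\le m(t)\le M(t)\le Ce^{\Lambda t}$.
\end{lemma}

\begin{lemma}\label{l:q}
\begin{enumerate}
\item The map $(v,\psi)\mapsto q(x,v,\psi)$ is a seminorm, bounded by $C(|v|+\|\psi\|_\infty)$, where the supremum is over $[0,1]\times\T$. The function $q$ is jointly continuous.
\item We have $q(x,v,\psi)=0$ if and only if there is a $C^1$ curve $\xi$ in $\R^d$ with $\xi_0=v$ and
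\begin{equation}\label{eq:deg}
\psi_t(y)=\dot\xi_t-A(y)\xi_t\qquad\text{on }[0,1]\times\T .
\end{equation}
Moreover $q(x,v,0)\ge c|v|$.
\item For all $T\ge1$, $z\in\R^d$ and continuous $\psi$ on $[0,T]\times\T$,
\[
\E_x|V_T-z|\ge ce^{\Lambda T}q(x,v,\psi).
\]
\end{enumerate}
\end{lemma}

\section{Proofs of the main results}\label{s:proofs}
\subsection{Propagation of chaos: proof of Proposition \ref{p:poc}}
\begin{proof}
Point 1. Let $\bar\mu^N_t$ be the empirical measure of the $\bar X^i_t$, and let $P_t$ be the semigroup of \eqref{eq:frozen}. For continuous $f$, the variable $\int f\,d\bar\mu^N_t$ has variance $O(1/N)$ and mean $\int P_tf\,d\mu_\x\to\int f\,d\mu$. So $\bar\mu^N_t\to\mu$ in probability, and $\rho_t=\|b_{\bar\mu^N_t}-b_\mu\|_{C^1}$ satisfies $\E\int_0^T\rho_t\,dt\to0$.

Lift the paths to $\R^d$ and put $\delta_t=\max_i|X^{i,N}_t-\bar X^i_t|$. The noises cancel, so $\delta_t\le C\int_0^t(\delta_s+\rho_s)\,ds$. Hence $\delta_t\le C_T\int_0^T\rho_s\,ds$. The matrices of \eqref{eq:tangent} and \eqref{eq:U} differ by at most $C(\delta_t+\rho_t)$ in each diagonal block, and by at most $C\delta_t/N$ in every other block. Their difference thus has norm at most $C(\delta_t+\rho_t)$ in both operator norms. Duhamel's formula gives the claim.

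Point 2. We have $\|U_t\|\le e^{Lt}\|u\|$, and so $\|\varphi_t\|_\infty\le C_T\|u\|$. The first bound follows from
\begin{equation}\label{eq:duhamel}
U^i_t=J^i_tu^i+\frac1N\int_0^tJ^i_{s,t}\varphi_s(\bar X^i_s)\,ds .
\end{equation}
In particular $|U^i_t|\le C_Tw_i$. Changing the $i$-th path changes only the $i$-th block row and block column of the matrix of \eqref{eq:U}. Apply the difference of the two matrices to $U_t$. The $i$-th component of the result is at most $C|U^i_t|+C\|U_t\|/N$, and every other component is at most $C|U^i_t|/N$. The sum is at most $C_Tw_i$, so Gronwall's lemma gives $\|U_t-\tilde U_t\|\le C_Tw_i$. Finally, $\|\varphi_t-\tilde\varphi_t\|_\infty\le C\|U_t-\tilde U_t\|+C|U^i_t|$.
\end{proof}

\subsection{The lower bound: proofs}
\subsubsection{Proof of Proposition \ref{p:growth}}
\begin{proof}
Put $z=\sum_jU^j_T$ and $\Theta=\sum_i|U^i_T-z/N|$. For any $e\in\R^d$ we have $|z-Ne|\le\sum_i|U^i_T-e|$. Hence $\Theta\le2\|U_T\|_*$.

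Fix $i\notin\cH$, and let $\E^i$ denote integration over $W^i$ alone. Put $\varphi^{(i)}=\E^i\varphi$ and $z^{(i)}=\E^iz$. These do not depend on $W^i$. By Proposition \ref{p:poc}(2), they differ from $\varphi$ and $z$ by at most $C_Tw_i$. Since $NU^i_T=V_T(\bar X^i;Nu^i,\varphi)$,
\[
|NU^i_T-z|\ge\big|V_T(\bar X^i;Nu^i,\varphi^{(i)})-z^{(i)}\big|-C_Tw_i .
\]
Lemma \ref{l:q}(3), applied with the other noises frozen, gives
\[
\E^i|NU^i_T-z|\ge ce^{\Lambda T}q(x^i,Nu^i,\varphi^{(i)})-C_Tw_i .
\]
Now condition on $\cG$. The function $q$ is convex in the field, and $\E[\varphi^{(i)}|\cG]=\E[\varphi|\cG]$. Apply Jensen's inequality, sum over $i\notin\cH$ and divide by $N$. Since $\sum_iw_i\le2k$, we obtain
\[
\E[\Theta\,|\,\cG]\ge ce^{\Lambda T}S(u)-C_T/N .
\]
Changing $W^i$ changes $\Theta$ by at most $C_Tw_i$. The Efron--Stein inequality therefore yields
\[
\operatorname{Var}(\Theta\,|\,\cG)\le C_T\sum_{i\notin\cH}w_i^2\le C_T\max_{i\notin\cH}w_i .
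\]
The last two displays prove the claim with $c_0=c/2$.
\end{proof}

\subsubsection{Proof of Proposition \ref{p:seed}}
\begin{proof}
\emph{Step 1: the large coordinates.} We separate large coordinates from small ones, in the spirit of the compactness method for polymers in \cite{BC}. Label the particles so that $\sum_l|u^i_l|$ is nonincreasing in $i$; it is then at most $k/i$. Along a subsequence, $x^j\to x^j_*$ and $u^j_l\to v^j_l$ for all $j,l$, with $\sum_j|v^j_l|\le1$. Choose $n_N\to\infty$ so slowly that
\begin{equation}\label{eq:slow}
n_N/N\to0,\qquad\sum_l\sum_{j\le n_N}|u^j_l-v^j_l|\to0 .
\end{equation}
Take $\cH=\{1,\dots,n_N\}$. Then $\max_{i\notin\cH}|u^i_l|\le k/n_N\to0$.

Drive all the systems by one sequence $(W^j)_{j\ge1}$. Let $(X^{j,*},J^{j,*})$ be the diffusion \eqref{eq:frozen} and its Jacobian, started from $x^j_*$ with noise $W^j$. Put $v^j_\alpha=\sum_l\alpha_lv^j_l$ and
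\[
g^\alpha_t(y)=\sum_{j\ge1}B(y,X^{j,*}_t)J^{j,*}_tv^j_\alpha,\qquad t\le1 .
\]
Let $\psi^{N,\alpha}=\E[\varphi|\cG]$, where $\varphi$ is generated by $u_\alpha$. We claim that almost surely, uniformly in $t\le1$, $y$ and $|\alpha|_\infty\le1$,
\begin{equation}\label{eq:split}
\psi^{N,\alpha}=g^\alpha+r^{N,\alpha}+o(1),
\end{equation}
where $r^{N,\alpha}$ is bounded by $C$ and is $C$-Lipschitz in $(t,y)$.

Indeed, by Proposition \ref{p:poc}(2), the indices $j\in\cH$ contribute
$\sum_{j\in\cH}B(y,\bar X^j_t)J^j_tu^j_\alpha+O(n_N/N)$
to $\psi^{N,\alpha}$. This tends to $g^\alpha$, by \eqref{eq:slow} and the pathwise Lipschitz dependence on the starting points. Let $r^{N,\alpha}$ be the contribution of the other indices. It is clearly bounded and Lipschitz in $y$. By It\^o's formula, $\sum_{i\notin\cH}B(y,\bar X^i_t)U^i_t$ has drift bounded by $C(\|U_t\|+\|\dot U_t\|)\le C$. Its martingale part involves only the $W^i$ with $i\notin\cH$, and so has zero conditional expectation given $\cG$. Hence $r^{N,\alpha}$ is Lipschitz in $t$.

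\emph{Step 2: an event on which $g^\alpha$ is rough.} We define a linear map $\mathfrak l$ on fields and a matrix function $\beta$ as follows.
\begin{itemize}
\item[(a)] If $B(y,z)$ depends on $y$, choose $y_0,y_1$ such that $\beta=B(y_0,\cdot)-B(y_1,\cdot)\not\equiv0$, and put $\mathfrak l\psi=\psi(y_0)-\psi(y_1)$.
\item[(b)] Otherwise put $\beta=B(y_0,\cdot)$ and $\mathfrak l\psi=\psi(y_0)$, for any $y_0$.
\end{itemize}
In both cases $\beta$ is not identically zero. It has mean zero, being the Jacobian of a periodic map, so it is not constant.

The process $\mathfrak lg^\alpha_t=\sum_j\beta(X^{j,*}_t)J^{j,*}_tv^j_\alpha$ is a continuous semimartingale. The quadratic variations of its components on $[0,1]$ add up to $\sigma^2\sum_jQ_j(v^j_\alpha)$, where
\[
Q_j(v)=\sum_{r=1}^d\int_0^1\big|\partial_{z_r}\beta(X^{j,*}_t)J^{j,*}_tv\big|^2dt .
\]
Choose partitions of $[0,1]$ along which the discrete covariations of the $k$ processes given by the basis vectors of $\R^k$ converge almost surely. By bilinearity, almost surely and for all $\alpha$ at once,
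\begin{equation}\label{eq:rough}
\mathfrak lg^\alpha\text{ is Lipschitz in }t\quad\Longrightarrow\quad Q_j(v^j_\alpha)=0\text{ for all }j .
\end{equation}

Each $Q_j$ is positive definite with positive probability. To see this, let $\ell(z)$ be a row of some $\partial_{z_r}\beta(z)$ that is not identically zero. By Lemma \ref{l:support}(1) and (3), $\P_x(\ell(X_{1/d})J_{1/d}v\ne0)>0$ for all $x$ and $v\ne0$. Consider the linear forms $v\mapsto\ell(X_{n/d})J_{n/d}v$, for $n=1,\dots,d$. By the Markov property, as long as the common kernel of the earlier forms is nontrivial, the next form reduces it with positive conditional probability. With positive probability, then, the $d$ forms have trivial common kernel. On that event $Q_j$ is positive definite, by continuity in $t$.

Since $\R^k$ is finite dimensional, there is $j_0$ such that $v^j_\alpha=0$ for all $j\le j_0$ implies $v^j_\alpha=0$ for all $j$. Let $\Omega_0$ be the event that \eqref{eq:split} and \eqref{eq:rough} hold and $Q_1,\dots,Q_{j_0}$ are positive definite. The $Q_j$ are independent, so $\P(\Omega_0)>0$.

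\emph{Step 3: conclusion.} We show that $\liminf_N\min_{|\alpha|_\infty=1}S(u_\alpha)>0$ on $\Omega_0$. Fatou's lemma then provides $s$ and $p$ for all large $N$.

Fix a point of $\Omega_0$. Suppose that $S(u_{\alpha_N})\to0$ along a subsequence, with $|\alpha_N|_\infty=1$. Write $u=u_{\alpha_N}$ and $\psi^N=\psi^{N,\alpha_N}$. By \eqref{eq:split} and the Arzel\`a--Ascoli theorem, we may assume that $\alpha_N\to\alpha$ and $\psi^N\to\psi=g^\alpha+r$ uniformly, with $r$ Lipschitz.

Since $|\cH|=o(N)$, there are indices $i=i_N$ with $q(x^i,Nu^i,\psi^N)\to0$. By Lemma \ref{l:q}, $q(x,v,\psi^N)\ge c|v|-C$. So $Nu^{i_N}$ is bounded, and a limit point of $(x^{i_N},Nu^{i_N})$ is a zero of $q(\cdot,\cdot,\psi)$. Hence $\psi$ has the form \eqref{eq:deg} for some curve $\xi$.

In case (a), $\mathfrak l\psi_t=(A(y_1)-A(y_0))\xi_t$ is Lipschitz in $t$. In case (b), $\psi$ does not depend on $y$, so $\xi\equiv0$ by \eqref{eq:kernel}, and $\mathfrak l\psi\equiv0$. In both cases $\mathfrak lg^\alpha=\mathfrak l\psi-\mathfrak lr$ is Lipschitz. By Step 2, $v^j_\alpha=0$ for all $j$. Then \eqref{eq:slow} gives $\sum_{j\in\cH}|u^j|\to0$.

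We have $q(x,\xi_0,\psi)=0$ for every $x$. Since $q$ is a seminorm,
\[
c|Nu^i-\xi_0|\le q(x^i,Nu^i-\xi_0,0)\le q(x^i,Nu^i,\psi^N)+C\|\psi^N-\psi\|_\infty .
\]
Sum over $i\notin\cH$ and divide by $N$. The indices in $\cH$ are negligible, so
\begin{equation}\label{eq:flat}
\sum_{i=1}^N|u^i-\xi_0/N|\to0 .
\end{equation}
Consequently $\psi_0(y)=\lim\sum_iB(y,x^i)u^i=\int B(y,z)\xi_0\,\mu(dz)$. At $t=0$, \eqref{eq:deg} now says that $A(y)\xi_0+\int B(y,z)\xi_0\,\mu(dz)$ is constant in $y$. Assumption \ref{a:coup} gives $\xi_0\in\mathsf E$. But then \eqref{eq:flat} implies $\|u\|_*\to0$, which contradicts \eqref{eq:basis}.
\end{proof}

\subsubsection{Proof of Proposition \ref{p:stop}}
\begin{proof}
Suppose that no $n$ works. For each $n$, choose $N\ge n$, a configuration $\x$ with $\mathcal W_1(\mu_\x,\mu)<1/n$, and a subspace $\cU$ for which every stopping time with values in $\{1,\dots,n\}$ fails. Take an Auerbach basis of $\cU$, and representatives $u_l$ of minimal norm $\|\cdot\|$. They satisfy \eqref{eq:basis}. Apply Proposition \ref{p:seed}, and let $\Omega_N$ be the event $\{\min_{|\alpha|_\infty=1}S(u_\alpha)\ge s\}$. It depends only on the noise up to time $1$, and $\P(\Omega_N)\ge p$.

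Fix an integer $T\ge1$ such that
\begin{equation}\label{eq:T}
p\Big((\Lambda-a)T+\log\frac{c_0s}{2k}\Big)>L+|a| .
\end{equation}
By Propositions \ref{p:growth} and \ref{p:poc}(1), for each fixed $\alpha$ with $|\alpha|_\infty=1$,
\[
\P\big(\Omega_N\cap\{\|\J_Tu_\alpha\|_*<\tfrac34c_0se^{\Lambda T}\}\big)\to0 .
\]
The map $\alpha\mapsto\|\J_Tu_\alpha\|_*$ is $ke^{LT}$-Lipschitz. Using a finite net, we get the same statement for all such $\alpha$ at once, with $\frac12$ in place of $\frac34$. Since $\|u_\alpha\|_*\le k$, it follows that
$Y_T(\cU)\ge\Lambda T+\log\frac{c_0s}{2k}$
on $\Omega_N$, outside an event of vanishing probability.

Let $\tau=T$ on $\Omega_N$, and $\tau=1$ otherwise. We always have $|Y_t|\le Lt$. By \eqref{eq:T}, $\E_\x[Y_\tau(\cU)-a\tau]>0$ far enough along the subsequence. Once $n\ge T$, this is a contradiction.
\end{proof}

\subsubsection{Proof of the lower bound in Theorem \ref{t:main}}
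\begin{proof}
Fix $a<\inf_\cM\Lambda$. Cover $\cM$ by finitely many of the balls given by Proposition \ref{p:stop}. Let $O$ be their union and $n$ the largest of the corresponding integers. Take $N\ge n$ large enough that the quotient has a $k$-dimensional subspace $\cU$, and let $\mathbf X_0\sim\pi_N$.

We define integer stopping times, starting from $\tau_0=0$. If $\mu^N_{\tau_j}\in O$, let $\tau_{j+1}-\tau_j$ be the time of Proposition \ref{p:stop} for the state $(\mathbf X_{\tau_j},\J_{\tau_j}\cU)$ and the shifted noise. It can be chosen measurably in the state, by taking the optimal rule given by backward induction. If $\mu^N_{\tau_j}\notin O$, let $\tau_{j+1}=\tau_j+1$.

The minimal expansion of a composition is at least the product of the minimal expansions. Hence $Z_t=Y_t(\cU)-at$ satisfies
\[
\E\big[Z_{\tau_{j+1}}-Z_{\tau_j}\,\big|\,\text{past up to }\tau_j\big]\ge-(L+|a|)\mathbf 1\{\mu^N_{\tau_j}\notin O\}.
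\]
For an integer $t$, sum over the $j$ with $\tau_j<t$. The first $\tau_j\ge t$ is at most $t+n$, and $Z$ is $(L+|a|)$-Lipschitz. By stationarity,
\[
\E Z_t\ge-(L+|a|)\big(n+t\,\pi_N(\mu_\x\notin O)\big).
\]
Lift $\cU$ to a $k$-dimensional subspace of $(\R^d)^N$. On it, $\|\cdot\|_*$ is equivalent to the Euclidean norm. By the max-min formula for singular values, $Y_t(\cU)-\log s_k(\J_t)$ is bounded above uniformly in $t$, for fixed $N$. Dividing by $t$ and letting $t\to\infty$, we find
\[
\lambda^N_k\ge a-(L+|a|)\,\pi_N(\mu_\x\notin O).
\]
Assumption \ref{a:eq} now gives \eqref{eq:lower}.
\end{proof}

\subsection{The upper bounds: proofs}
We use the following consequence of Assumption \ref{a:eq} and Skorokhod's representation theorem. Every subsequence has a further subsequence along which the measures $\mu_\x$, with $\x\sim\pi_N$, can be coupled so as to converge almost surely to a random element of $\cM$. The functions of $\x$ below are symmetric, so they are functions of $\mu_\x$.

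\subsubsection{Proof of the upper bound in Theorem \ref{t:main}}
\begin{proof}
Let $R_{N,T}(\x)=\sup_{\|u\|=1}\E_\x\|\J_Tu\|$. By \eqref{eq:generic}, the Markov property and Jensen's inequality,
\[
\lambda^N_1\le\int\frac1T\log R_{N,T}\,d\pi_N ,
\]
and the integrand is bounded by $L$. We show that, if $\mu_\x\to\mu\in\cM$ and $a>\Lambda(\mu)$, then
\begin{equation}\label{eq:R}
\limsup_{N\to\infty}R_{N,T}(\x)\le C_a(1+T)^2e^{aT},
\end{equation}
with $C_a$ independent of $T$. Fatou's lemma, applied as $N\to\infty$ and then as $T\to\infty$, then gives \eqref{eq:upper}.

The displacement $X_t-X_0$ is a periodic function of the starting point $x$. Hence
\begin{equation}\label{eq:meanJ}
\int_\T J_t\,dx=I .
\end{equation}
So $M(t)\ge1$, $\Lambda\ge0$ and $a>0$. Also $M(t)\le C_ae^{at}$.

By Proposition \ref{p:poc}(1), it is enough to bound $\E\|U_T\|$ along an arbitrary sequence of vectors with $\|u\|=1$. The field $\varphi$ is adapted, so \eqref{eq:duhamel} gives
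\begin{equation}\label{eq:Ubound}
\E\|U_T\|\le M(T)+\int_0^TM(T-s)\,\E\|\varphi_s\|_\infty\,ds .
\end{equation}
Inserting \eqref{eq:duhamel} into the definition of $\varphi$ gives $\varphi_t=h_t+\int_0^t\Gamma^N_{s,t}\varphi_s\,ds$, where
\[
h_t(y)=\sum_jB(y,\bar X^j_t)J^j_tu^j,\qquad\Gamma^N_{s,t}f(y)=\frac1N\sum_jB(y,\bar X^j_t)J^j_{s,t}f(\bar X^j_s).
\]
We have $\E\|h_t\|_\infty\le CM(t)$. For fixed $s,t,y$ and continuous $f$, the law of large numbers shows that $\Gamma^N_{s,t}f(y)$ converges in $L^2$ to
\[
\Gamma_{t-s}f(y)=\int\nabla P_{t-s}[K(y,\cdot)](x)f(x)\,\mu(dx).
\]
These maps are equicontinuous in $(y,f)$ for bounded $f$. Moreover $\varphi_s$ stays in a fixed ball of $C^1(\T)$, which is relatively compact in $C(\T)$. Therefore
\[
\varphi_t=\tilde h_t+\int_0^t\Gamma_{t-s}\varphi_s\,ds,\qquad\E\|\tilde h_t-h_t\|_\infty\to0\ \text{ boundedly on }[0,T].
\]

Put $\eta_t=-\int_0^tP^*_{t-s}\dv(\mu\varphi_s)\,ds$, an element of the Sobolev space $H^{-1}(\T)$. The last equation reads $\varphi_t=\tilde h_t+b_{\eta_t}$. So $\eta$ is the mild solution of $\partial_t\eta=\cL\eta-\dv(\mu\tilde h)$ with $\eta_0=0$. The operator $\cL$ is a lower-order perturbation of $\frac{\sigma^2}2\Delta$. It has compact resolvent and generates an analytic semigroup on $H^{-1}$. By Assumption \ref{a:stab}, $\|e^{t\cL}\|\le C_ae^{at}$. Since $\|b_\eta\|_\infty\le C\|\eta\|_{H^{-1}}$,
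\[
\|\varphi_t\|_\infty\le\|\tilde h_t\|_\infty+C_a\int_0^te^{a(t-s)}\|\tilde h_s\|_\infty\,ds .
\]
Thus $\limsup_N\E\|\varphi_t\|_\infty\le C_a(1+t)e^{at}$. Together with \eqref{eq:Ubound}, this proves \eqref{eq:R}.
\end{proof}

\subsubsection{Proof of Theorem \ref{t:bulk}}
\begin{proof}
Let $f_T(s)=(T^{-1}\log s-\lambda_*)_+$, a Lipschitz function of $s>0$. By \eqref{eq:kingman},
\[
\frac1N\sum_k(\lambda^N_k-\lambda_*)_+\le\int F_{N,T}\,d\pi_N,\qquad F_{N,T}(\x)=\frac1N\E_\x\sum_kf_T(s_k(\J_T))\le2Ld .
\]
Let $\mu_\x\to\mu\in\cM$. The coupling matrix in \eqref{eq:U} has $N^2$ blocks of size $O(1/N)$, so its Hilbert--Schmidt norm is bounded. By Duhamel's formula and Proposition \ref{p:poc}(1),
\[
\E\|\J_T-\operatorname{diag}(J^1_T,\dots,J^N_T)\|_{\rm HS}=o(\sqrt N).
\]
The Mirsky and Cauchy--Schwarz inequalities give $\limsup_NF_{N,T}(\x)\le d\,\E_\mu f_T(|J_T|)$. This tends to zero as $T\to\infty$, because $\bar\lambda(\mu)\le\lambda_*$. Fatou's lemma proves the first claim.

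For $d=1$, the sum of the exponents is the mean trace of the matrix of \eqref{eq:tangent}. Also $\bar\lambda(\mu)=\int b_\mu'\,d\mu$. Hence $N^{-1}\sum_k\lambda^N_k\to\bar\lambda$, and the second claim follows from the first.
\end{proof}

\subsection{The value of the limit and gradient systems: proofs}
\subsubsection{Proof of Theorem \ref{t:sign}}
\begin{proof}
For fixed $t$, the quantities $m(t)$ and $M(t)$ depend continuously on $\mu$, by Gronwall's lemma. At each $\mu\in\cM$ their ratio is bounded in $t$, by Lemma \ref{l:moment}. So \eqref{eq:mM} implies that $\Lambda$ is continuous on $\cM$.

Let $d=1$. Then $J_t>0$, and \eqref{eq:meanJ} gives $m(t)\le1\le M(t)$. By Lemma \ref{l:moment}, $\Lambda=0$. Testing the equation $\frac{\sigma^2}2\mu''=(b_\mu\mu)'$ against $\log\mu$ gives
\[
\bar\lambda=\int b_\mu'\,d\mu=-\frac{\sigma^2}2\int\frac{(\mu')^2}\mu\,dy .
\]
This is negative, since a constant density would force $A\equiv0$.

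Let $d\ge2$. Let $\chi$ be a smooth periodic solution of $\frac{\sigma^2}2\Delta\chi+b_\mu\cdot\nabla\chi=\int b_{\mu,1}\,d\mu-b_{\mu,1}$, where $b_{\mu,1}$ is the first component of $b_\mu$. The generator of \eqref{eq:frozen} maps the function $x_1+\chi(x)$ on $\R^d$ to a constant. Let $\omega$ be the gradient of this function. Differentiating Dynkin's formula in $x$, we get
\[
\E_x[\omega(X_t)\cdot J_tv]=\omega(x)\cdot v .
\]
Since $\omega$ has nonzero mean, $\omega(y_0)\ne0$ for some $y_0$. By Lemma \ref{l:support}(4), for each unit vector $v$ the function $Z\mapsto\omega(y_0)\cdot Zv$ takes both signs on $\mathbb G$. By compactness of the sphere, finitely many $Z$ suffice for all $v$, and they lie in one set $\Sigma_t$. For this $t$ and all $x$, the variable $\omega(X_t)\cdot J_tv$ takes each sign with positive probability.

The continuous function $\E_x|\omega(X_t)\cdot J_tv|-|\omega(x)\cdot v|$ is thus positive on $\T\times\{|v|=1\}$. Hence, for some $\delta>0$ and all $x,v$,
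\[
\E_x|\omega(X_t)\cdot J_tv|\ge(1+\delta)|\omega(x)\cdot v| .
\]
Iterating gives $\Lambda\ge t^{-1}\log(1+\delta)>0$.

It remains to prove that $\bar\lambda<\Lambda$. Put $h(x,v)=\liminf_ne^{-\Lambda n}\E_x|J_nv|$. By Lemma \ref{l:moment}, $c|v|\le h(x,v)\le C|v|$. For integer $t$ and $v\ne0$, Fatou's lemma shows that $\zeta=e^{-\Lambda t}h(X_t,J_tv)/h(x,v)$ satisfies $\E_x\zeta\le1$. Since $\Lambda>0$, we can fix $t$ so that $\zeta\le\frac14$ whenever $|J_t|<2$. The probability $\P_x(|J_t|<2)$ is positive because $I\in\Sigma_t$, and it is lower semicontinuous in $x$. So it is at least some $p>0$.

From $\log\zeta\le\zeta-1-\frac12\mathbf 1\{\zeta\le\frac14\}$ we get $\E_x\log\zeta\le-p/2$. Iterating, $\E_x\log|J_{nt}v|\le n(\Lambda t-p/2)+C$ for all $x$ and $|v|=1$. The one-particle version of \eqref{eq:generic} gives $\bar\lambda\le\Lambda-p/(2t)$.
\end{proof}

\subsubsection{Proof of Corollary \ref{c:grad}}
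\begin{proof}
The law $\pi_N$ has density proportional to
\[
\exp\Big(-\frac{2N}{\sigma^2}\int\big(\Phi+\tfrac12\Psi*\mu_\x\big)\,d\mu_\x\Big).
\]
By Sanov's theorem and Varadhan's lemma \cite{DZ}, $\mu_\x$ satisfies a large deviation principle with good rate function $\frac2{\sigma^2}(\mathcal F-\min\mathcal F)$. Minimizers satisfy $\mu\propto\exp(-2(\Phi+\Psi*\mu)/\sigma^2)$, so they are equilibria. This gives Assumption \ref{a:eq}. Assumption \ref{a:coup} was checked after its statement.

Let $\cL\eta=z\eta$ with $z\ne0$ and $\eta\ne0$. Then $\eta$ is smooth and has mean zero. Moreover $\cL\eta=\dv(\mu\nabla\mathcal Q\eta)$, where $\mathcal Q\eta=\sigma^2\eta/(2\mu)+\Psi*\eta$. Hence
\[
z\int\eta\,\overline{\mathcal Q\eta}\,dy=-\int|\nabla\mathcal Q\eta|^2d\mu<0 .
\]
The integral on the left is the sum of the second variations of $\mathcal F$ at $\mu$ in the directions $\operatorname{Re}\eta$ and $\operatorname{Im}\eta$, so it is nonnegative. Thus $z<0$, which gives Assumption \ref{a:stab}.

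Finally, $A=-\nabla^2(\Phi+\Psi*\mu)$ is symmetric. A nontrivial invariant subspace would make the mixed derivatives between that subspace and its orthogonal complement vanish. In that case, or if $A\equiv0$, the function $\Phi+\Psi*\mu$ splits.
\end{proof}

\section{Proofs of the auxiliary results}\label{s:aux}
We use two properties of the diffusion \eqref{eq:frozen}. First, it has a continuous positive transition density $p_h(x,y)$. Second, by Girsanov's theorem, its law under $\P_x$ has full support among continuous paths starting at $x$.

By Gronwall's lemma, $J_t$ and $V_t$ are continuous functions of the path, even for convergence in Lebesgue measure on $[0,t]$. In that sense, every piecewise constant path is a limit of continuous paths with prescribed endpoints, and every continuous path is a limit of piecewise constant ones.

\subsection{Proof of Lemma \ref{l:support}}
\begin{proof}
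Point 1 follows from the preceding remarks.

Point 2. Clearly $\Sigma_s\Sigma_t\subset\Sigma_{s+t}$. By the Lie product formula, $e^{tR}\in\Sigma_t$ for every $R$ in the convex hull of $A(\T)$. This hull is a neighbourhood of $0$ in $\cA$. Otherwise a nonzero linear form on $\cA$ would be nonnegative on $A(\T)$; since $A$ has mean zero, it would vanish there, which is impossible. So $I\in\Sigma_t$, and for each $R\in\cA$ we have $e^R\in\Sigma_t$ for large $t$. The claim follows.

Point 3. Suppose that $\ell$ is orthogonal to $\Sigma_tv$. Let $R_1,\dots,R_n\in\cA$. By the proof of Point 2, $e^{\theta_1R_1}\cdots e^{\theta_nR_n}\in\Sigma_t$ for all small $\theta_i$. Differentiating at zero gives $\ell\cdot R_1\cdots R_nv=0$, for every $n\ge0$. These vectors span a nonzero invariant subspace, which is $\R^d$. So $\ell=0$.

Point 4. The Fourier coefficients of $A=\nabla b_\mu$ are $\mathrm i\,\hat b_\mu(n)n^{\mathsf T}$. Their real and imaginary parts span $\cA$, so $\cA$ is spanned by matrices of rank one.

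Let $\mathcal C$ be the cone, and suppose that $\mathcal C\ne\R^d$. The span of $\mathcal C$ and the subspace $\mathcal C\cap(-\mathcal C)$ are invariant under $\mathbb G$, hence under $\cA$. So the first is $\R^d$ and the second is $\{0\}$.

Let $R=\xi\ell^{\mathsf T}\in\cA$ be nonzero, and choose $w\in\mathcal C$ with $\ell\cdot w\ne0$. If $\ell\cdot\xi=0$, then $e^{\theta R}w=w+\theta(\ell\cdot w)\xi\in\mathcal C$ for all real $\theta$. This gives $\pm\xi\in\mathcal C$, which is impossible. We may therefore rescale $R$ to be a projection. Letting $\theta\to\pm\infty$ in $e^{\theta R}=I-R+e^\theta R$ shows that $R$ and $I-R$ both preserve $\mathcal C$. In particular, after a change of sign, $\xi\in\mathcal C$.

Let $R'\in\cA$ be any other rank-one projection. Then $\xi=R'\xi+(I-R')\xi$ is a sum of two elements of $\mathcal C$. Applying $I-R$ gives two elements of $\mathcal C$ with sum zero, so both vanish. Thus $R'\xi\in\ker(I-R)=\R\xi$. The line $\R\xi$ is then invariant under $\cA$, which contradicts $d\ge2$.
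\end{proof}

\subsection{Proof of Lemma \ref{l:moment}}
\begin{proof}
By \eqref{eq:mM}, it is enough to show that $\inf_tm(t)/M(t)>0$. Put $n_t(x,v)=\E_x|J_tv|/M(t)$. This is a seminorm in $v$, and its maximum over $\T\times\{|v|=1\}$ is $1$. For $0<h\le1\le t$ and $|v|\le1$, the Markov property and the bound $|J_h-I|\le Ch$ give
\[
n_t(x,v)=\frac{M(t-h)}{M(t)}\int p_h(x,y)n_{t-h}(y,v)\,dy+O(h).
\]
The prefactor is at most $e^L$. So the family $(n_t)_{t\ge1}$ is equicontinuous on bounded sets.

Suppose that $m(t_j+1)/M(t_j+1)\to0$; necessarily $t_j\to\infty$. Along a subsequence, $n_{t_j}$ converges locally uniformly to a continuous family of seminorms $n\not\equiv0$. Since
\[
\inf_{x,\,|v|=1}\E_xn_{t_j}(X_1,J_1v)=\frac{m(t_j+1)}{M(t_j)}\to0,
\]
there are $x$ and a unit vector $v$ with $\E_xn(X_1,J_1v)=0$. By Lemma \ref{l:support}(1), $n$ vanishes on $\T\times\Sigma_1v$. By Lemma \ref{l:support}(3), $n\equiv0$, a contradiction.
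\end{proof}

\subsection{Proof of Lemma \ref{l:q}}
\begin{proof}
Point 1. The variable $V_1$ is linear in $(v,\psi)$ and bounded by $C(|v|+\|\psi\|_\infty)$. The number $q$ is its distance in $L^1$ to the closed subspace of functions of $X_1$. This gives everything except continuity in $x$.

Fix $(v,\psi)$. We may restrict the infimum to functions $f$ satisfying the same bound as $V_1$. Let $V^h$ solve \eqref{eq:V} on $[h,1]$ with $V^h_h=v$. Then $V_1=V^h_1+O(h)$. By the Markov property, $\E_x|V^h_1-f(X_1)|=\int p_h(x,y)F(y)\,dy$, with $F$ bounded uniformly in $f$ and $h$. So the functions $x\mapsto\E_x|V_1-f(X_1)|$ are equicontinuous, and their infimum is continuous.

Point 2. If \eqref{eq:deg} holds with $\xi_0=v$, then $V_t=\xi_t$ is deterministic and $q=0$.

Conversely, let $q=0$, so that $V_1=f(X_1)$ almost surely for some $f$. Then $|f(X_1)-V_{1-h}|=O(h)$, with a deterministic constant. Given the path up to time $1-h$, the variable $X_1$ has a positive density. So the essential oscillation of $f$ is $O(h)$ for every $h$, and $V_1$ is almost surely constant. By the remarks opening this section, $V_1$ takes this same value on every piecewise constant path.

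Fix $t\le1$ and $y_0\in\T$. Consider the path equal to $y$ on $[0,t)$ and to $y_0$ on $[t,1]$. The map $V_t\mapsto V_1$ is injective and does not depend on $y$. So the solution of \eqref{eq:V} along the constant path $y$ has, at time $t$, a value $\xi_t$ that does not depend on $y$. This is \eqref{eq:deg}.

If $\psi=0$, then \eqref{eq:deg} and \eqref{eq:kernel} force $v=0$. Continuity and compactness give $q(x,v,0)\ge c|v|$.

Point 3. Let $\mathcal K=\sigma(X_s:s\ge1)$. Both $J_{1,T}$ and $V_T-J_{1,T}V_1$ are $\mathcal K$-measurable. By the Markov property, $\E_x[V_1|\mathcal K]=\E_x[V_1|X_1]$. Therefore
\[
V_T-\E_x[V_T|\mathcal K]=J_{1,T}\big(V_1-\E_x[V_1|X_1]\big).
\]
The left side has $L^1$ norm at most $2\E_x|V_T-z|$. Conditioning on the path up to time $1$ shows that the right side has $L^1$ norm at least $m(T-1)\,q(x,v,\psi)$. Lemma \ref{l:moment} completes the proof.
\end{proof}

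\end{document}
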